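\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newcommand{\leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cs}{\mathcal S}
\newcommand{\cg}{\mathcal G}
\newcommand{\ca}{\mathcal A}
\newcommand{\ck}{\mathcal K}
\newcommand{\cl}{\mathcal L}
\newcommand{\cz}{\mathcal Z}
\newcommand{\cv}{\mathcal V}
\newcommand{\vare}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem*{Maintheorem}{Main Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\numberwithin{equation}{section}
\title[Sharp return times for non-uniformly expanding maps]{Sharp return times and mixing rates for non-uniformly expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that the set of points at which a non-uniformly expanding map has not begun to expand by time $n$ has measure $O(n^{-\gamma})$. Alves, Luzzatto and Pinheiro constructed a Markov tower whose return time has tail $O(n^{-\gamma})$. We obtain the tail $O(n^{-\gamma-1})$, which is optimal for every $\gamma>0$, and hence decay of correlations at rate $n^{-\gamma}$. For local diffeomorphisms this gives an exact converse to Young's theorem on polynomial mixing. In the presence of a singular set the converse holds up to a power of $\log n$, and an example shows that such a factor cannot be avoided. We also remove the logarithmic loss from Gou\"ezel's estimate in terms of the first hyperbolic time.
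\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

This paper determines the polynomial rate of mixing that follows from knowing how soon the typical orbits of a map begin to expand. We state the statistical conclusions first, then the theorem on Markov towers that lies behind them, and then the converse results.

\subsection{Statistical properties}

Let $M$ be a compact Riemannian manifold without boundary and let $\leb$ be its normalized volume. Let $\cs\subset M$ be a closed set of measure zero, and let $f:M\to M$ be a measurable map which is a $C^1$ local diffeomorphism outside $\cs$. Maps of an interval or a cylinder are included by gluing the boundary and adding it to $\cs$. Write $d(x)=\dist(x,\cs)$, with $d\equiv1$ if $\cs=\emptyset$. We assume throughout that there are $B>1$, $\beta\ge1$ and $0<\alpha\le1$ such that, for $x\notin\cs$, unit vectors $v\in T_xM$ and $\dist(x,y)<d(x)/2$,
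\begin{enumerate}
\item[(S1)] $B^{-1}d(x)^\beta\le\|Df(x)v\|\le Bd(x)^{-\beta}$;
\item[(S2)] $\big|\log\|Df(x)^{-1}\|-\log\|Df(y)^{-1}\|\big|\le B\dist(x,y)^\alpha d(x)^{-\beta}$;
\item[(S3)] $\big|\log|\det Df(x)|-\log|\det Df(y)|\big|\le B\dist(x,y)^\alpha d(x)^{-\beta}$.
\end{enumerate}
For $\alpha=1$ these are the conditions of \cite{ALP}; one can always increase $\beta$, so $\beta\ge1$ is no restriction. Every $C^{1+\alpha}$ local diffeomorphism satisfies them with $\cs=\emptyset$.

We write $\varphi_n=\sum_{j<n}\varphi\circ f^j$, and we abbreviate absolutely continuous invariant probability to \emph{acip}. For an acip $\mu$ put
\[
\mathcal C_n(\varphi,\chi)=\Big|\int\varphi\,(\chi\circ f^n)\,d\mu-\int\varphi\,d\mu\int\chi\,d\mu\Big|.
\]
We say that \emph{correlations decay at rate $n^{-\gamma}$} if for each H\"older exponent $a\in(0,1]$ there is $C$ such that $\mathcal C_n(\varphi,\chi)\le C\|\varphi\|_a\|\chi\|_\infty n^{-\gamma}$ for all $a$-H\"older $\varphi$, bounded $\chi$ and $n\ge1$.

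Alves, Luzzatto and Pinheiro \cite{ALP} measure the lack of expansion as follows. Fix $\lambda>0$, $\delta\in(0,1]$ and a small $\vare>0$; for us any $\vare<\alpha\lambda/(4\beta)$ will do. Let $d_\delta=d$ where $d\le\delta$, and $d_\delta=1$ elsewhere. Let $\Gamma_n$ be the set of points $x$ for which one of the inequalities
\begin{equation}\label{e.gamma}
\frac1k\sum_{j=0}^{k-1}\log\|Df(f^jx)^{-1}\|^{-1}\ge\frac\lambda2,
\qquad
\frac1k\sum_{j=0}^{k-1}-\log d_\delta(f^jx)\le2\vare
\end{equation}
fails for some $k\ge n$. They prove that, for transitive $f$, the bound $\leb(\Gamma_n)=O(n^{-\gamma})$ with $\gamma>1$ gives decay of correlations at rate $n^{-\gamma+1}$, and the Central Limit Theorem if $\gamma>2$. Gou\"ezel \cite{Go} extended this to exponential and stretched exponential rates, and obtained the same exponent in the polynomial case. Bose and Murray \cite{BM} compared the estimates given by hyperbolic times with the sharp ones for a family of intermittent maps.

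We combine the two conditions in \eqref{e.gamma} into the single observable
\[
\psi=\log\|Df^{-1}\|^{-1}-\frac\beta\alpha\log^+\frac\delta d,
\qquad \psi=-\infty\ \text{on }\cs ,
\]
which is bounded above by (S1). For $\lambda'>0$ let
\[
\Lambda_n=\{x:\psi_n(x)<\lambda'n\}.
\]
With $\lambda'=\lambda/2-2\vare\beta/\alpha$ we have $\Lambda_n\subset\Gamma_n$. Unlike $\Gamma_n$, the set $\Lambda_n$ depends only on the first $n$ iterates.

\begin{theorem}\label{t.stat}
Suppose that $\leb(\Lambda_n)=O(n^{-\gamma})$ for some $\delta,\lambda',\gamma>0$, as is the case if $\leb(\Gamma_n)=O(n^{-\gamma})$. Then there are finitely many ergodic acips whose basins cover almost all of $M$, and only one if $f$ has a dense orbit avoiding $\cs$. Each of them has the form $\frac1q\sum_{j<q}f^j_*\mu_0$, where $\mu_0$ is $f^q$-invariant and the correlations of $(f^q,\mu_0)$ decay at rate $n^{-\gamma}$. If $\gamma>1$, then $(f^q,\mu_0)$ satisfies the Central Limit Theorem for H\"older observables.
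\end{theorem}

\subsection{Markov structure}

A \emph{Markov tower} consists of a convex open ball $\Delta\subset M\setminus\cs$, a countable partition (mod 0) of $\Delta$ into open sets $U$, and a return time $R:\Delta\to\mathbb N$ constant on each $U$. The induced map $F=f^R$ must have the following properties, for some $C>0$ and $\sigma<1$.
\begin{enumerate}
\item[(M1)] \emph{Markov:} $F$ maps each $U$ diffeomorphically onto $\Delta$, and $f^j(U)\cap\cs=\emptyset$ for $0\le j<R$.
\item[(M2)] \emph{Expansion:} $\|DF(x)^{-1}\|\le\sigma^{R}$ and $\|Df^{R-j}(f^jx)^{-1}\|\le C\sigma^{R-j}$ for $0\le j<R$.
\item[(M3)] \emph{Distortion:} $\log|\det DF(x)/\det DF(y)|\le C\dist(Fx,Fy)^\alpha$ for $x,y\in U$.
\end{enumerate}
These imply properties (1)--(3) in the Main Theorem of \cite{ALP}. In the towers constructed below the inverse branches extend to a larger ball, so each $U$ is a topological ball whose boundary is as smooth as $f$.

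It is standard that $F$ has an ergodic invariant probability $\nu$ whose density is bounded away from $0$ and $\infty$. If $R$ is integrable, the normalization of $\sum_{j\ge0}f^j_*(\nu|\{R>j\})$ is an ergodic acip, which we say is \emph{generated} by the tower.

\begin{Maintheorem}
Suppose that $\sum_n\leb(\Lambda_n)/n<\infty$ for some $\delta$ and $\lambda'$. Then there are finitely many Markov towers such that almost every orbit enters one of their bases. Each of them satisfies, for some $C,\eta>0$ and all $n\ge1$,
\[
\leb\{R>n\}\le C\Big(\frac{\leb(\Lambda_n)}n+e^{-\eta n}\Big).
\]
In particular, for every $\gamma>0$,
\[
\leb(\Gamma_n)=O(n^{-\gamma})\quad\Longrightarrow\quad\leb\{R>n\}=O(n^{-\gamma-1}).
\]
\end{Maintheorem}

The bound in \cite{ALP} and \cite{Go} is $O(n^{-\gamma})$. For $\gamma\le1$ that bound does not even make $R$ integrable. We need neither transitivity nor any regularity of the sequence $\leb(\Lambda_n)$. The new bound is optimal: for each $\gamma>0$ there is a $C^{1+\alpha}$ circle map, with $\alpha=1/(1+\gamma)$, for which $\leb(\Gamma_n)=O(n^{-\gamma})$ and no Markov tower has tail $o(n^{-\gamma-1})$. See Section~\ref{s.examples}.

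Gou\"ezel also considers the first time at which inequalities like \eqref{e.gamma} hold. Call a positive sequence $u_n$ \emph{of polynomial type} if $u_k\le Cu_n$ for $n/2\le k\le n$. If that first time has a tail $O(u_n)$ of polynomial type, he obtains return times with tail $O(u_n\log n)$, and he leaves open whether the loss of $\log n$ is real \cite[\S1.3]{Go}. It is not. His time is bounded below by
\[
h(x)=\min\{n\ge1:\psi_n(x)\ge\lambda'n\}.
\]

\begin{theorem}\label{t.first}
Suppose that $h<\infty$ almost everywhere. Then there are finitely many Markov towers such that almost every orbit enters one of their bases, and each of them satisfies
\[
\leb\{R>n\}\le C\sum_{t=0}^ne^{-\eta t}\leb\{h>n-t\}.
\]
In particular, if $\leb\{h>n\}=O(u_n)$ with $u_n$ of polynomial type, then $\leb\{R>n\}=O(u_n)$.
\end{theorem}

\subsection{The converse to Young's theorem}

Young \cite{Yo} showed that a tower with tail $O(n^{-\gamma-1})$ gives decay of correlations at rate $n^{-\gamma}$. Starting from that rate, Alves, Freitas, Luzzatto and Vaienti \cite{AFLV} recovered a tower with tail $O(n^{-\gamma+1})$, and Bunimovich and Su \cite{BS} improved this to $O(n^{-\gamma})$. Alves, Matias and Melbourne \cite{AMM} record the remaining discrepancy of one in the exponent as the best result available. For local diffeomorphisms we remove it.

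\begin{theorem}\label{t.equiv}
Let $f$ be a $C^{1+\alpha}$ local diffeomorphism and let $\mu$ be a mixing acip with all Lyapunov exponents positive. For every $\gamma>0$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\mu$ is generated by a Markov tower with $\leb\{R>n\}=O(n^{-\gamma-1})$;
\item[(b)] correlations decay at rate $n^{-\gamma}$;
\item[(c)] $\mu\{|\varphi_n/n-\int\varphi\,d\mu|>\vare\}=O(n^{-\gamma})$ for every continuous $\varphi$ and every $\vare>0$.
\end{enumerate}
\end{theorem}

The new implication is (c)$\Rightarrow$(a). When $\cs\ne\emptyset$, the best tail previously deduced from (b) is $O(n^{-\gamma+\vare})$, in \cite{BS}. There one assumes that $\leb\{d<\vare\}$ is polynomially small and that $d\mu/d\leb\in L^q$ for some $q>1$, which implies \eqref{e.near} below. In this setting the exact converse turns out to be false, but only by a logarithmic factor.

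\begin{theorem}\label{t.sing}
Let $\gamma>0$.
\begin{enumerate}
\item Let $\mu$ be an acip whose correlations decay at rate $n^{-\gamma}$. Suppose that $\int\log\|Df^{-1}\|\,d\mu<0$ and that, for some $C,\kappa>0$,
\begin{equation}\label{e.near}
\mu\{d<\vare\}\le C\vare^\kappa\quad\text{for all }\vare>0.
\end{equation}
Then $\mu$ is generated by a Markov tower with $\leb\{R>n\}=O(n^{-\gamma-1}(\log n)^b)$ for some $b>0$.
\item There is a piecewise affine circle map satisfying all these hypotheses, with $d\mu/d\leb\in L^q$ for some $q>1$, which has no Markov tower with such a tail for any $b<1$.
\end{enumerate}
\end{theorem}

We do not determine the best $b$. Nor do we treat the converse for stretched exponential rates, or the partially hyperbolic systems of \cite{AMM}.

\subsection{Remarks}

\subsubsection*{Strategy.}
We build a tower in which long return times are, up to an exponentially small set, caused by a lack of expansion. Now follow an orbit through its successive returns. It typically returns of the order of $n$ times before time $\theta n$, where $\theta$ is small. Each return is a new chance to begin an excursion of length greater than $n$ with little expansion. These events are disjoint, and each of them places the initial point in $\Lambda_n$. Hence $\leb(\Lambda_n)$ is at least of the order of $n\leb\{R>n\}$. The model is the fluctuation theory of random walks: hyperbolic times are ladder times, and the summability condition in the Main Theorem is the analogue of Spitzer's criterion \cite{Sp} for a ladder time to have finite mean.

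\subsubsection*{Technical issues.}
Hyperbolic times come from \cite{Al,ABV}, and Lemmas~\ref{l.branch} and~\ref{l.ball} are variants of results in \cite{ABV}. To prevent overlaps we use Pinheiro's nested sets \cite{Pi}, and then induce a second time to recover a round base. The principle that few points can have many hyperbolic times without returning is due to Gou\"ezel \cite{Go}. We need it in a stronger form, as a bound on a density (Proposition~\ref{p.key}), and we prove it by a covering argument.

\subsubsection*{Overview of the paper.}
Section~\ref{s.scale} deals with hyperbolic times. Sections~\ref{s.partition} and~\ref{s.induced} construct the tower, and Section~\ref{s.metric} contains the exponential estimates. The Main Theorem and Theorems~\ref{t.stat} and~\ref{t.first} are proved in Section~\ref{s.tail}, and the converse results in Section~\ref{s.converse}. The examples are in Section~\ref{s.examples}. The letter $C$ denotes constants that may change from line to line.

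\section{Reaching large scale}\label{s.scale}

Fix $\delta$, a constant $c>0$ and an upper bound $A\ge1$ for $\psi$. We call $\Phi_n=\psi_n-cn$ the \emph{height} at time $n$. It increases by at most $A$ at each step. For $K\ge0$, we say that $n\ge0$ is a \emph{$K$-hyperbolic time} for $x$ if
\[
\Phi_n(x)\ge\Phi_j(x)-K\quad\text{for all }0\le j\le n.
\]
In that case $n-j$ is $K$-hyperbolic for $f^jx$. When $K=0$ we simply say \emph{hyperbolic}. The set
\[
G=\{x:\sup\nolimits_n\Phi_n(x)=+\infty\}
\]
is forward invariant. Its points never hit $\cs$ and have infinitely many hyperbolic times.

\subsubsection*{Inverse branches.}
A \emph{branch of order} $|g|=n$ is a $C^1$ map $g$ from a connected open set into $M$ such that $f^n\circ g$ is the identity and $f^j\circ g$ avoids $\cs$ for $0\le j<n$. Two branches of the same order on the same domain coincide as soon as their images meet. We refer to this as \emph{uniqueness}.

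\begin{Lemma}\label{l.branch}
For each $K\ge0$ there are $r_K,C_K>0$, with $C_K(2r_K)^\alpha\le\log2$, having the following property. If $n$ is $K$-hyperbolic for $x$, there is a branch $g=g_{x,n}$ of order $n$ on the convex ball $B(f^nx,r_K)$ such that $g(f^nx)=x$ and
\begin{enumerate}
\item $\|D(f^j\circ g)\|\le2e^{K-c(n-j)}$ for $0\le j\le n$;
\item both $\sum_{j<n}|\psi(f^jgy)-\psi(f^jgz)|$ and $\log|\det Dg(y)/\det Dg(z)|$ are at most $C_K\dist(y,z)^\alpha$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $x_j=f^jx$, $d_j=d(x_j)$ and $a_j=\prod_{i=j}^{n-1}\|Df(x_i)^{-1}\|$. By the definition of $\psi$,
\[
a_j\le e^{K-c(n-j)}\min\{1,(d_j/\delta)^{\beta/\alpha}\}\qquad(0\le j<n).
\]
Thus $a_j/d_j$ and $a_j^\alpha/d_j^\beta$ are at most $Ce^{-\alpha c(n-j)}$, with $C$ independent of $x$ and $n$. Choose $r_K$ below the convexity radius, and so small that
\[
2a_jr_K<d_j/10\quad\text{for all }j,\qquad\sum_{j<n}B(2a_jr_K)^\alpha d_j^{-\beta}\le\log2 .
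\]
We construct, for $j=n,n-1,\dots,0$, branches $g_j$ of order $n-j$ on $B(x_n,r_K)$ with $g_j(x_n)=x_j$ and $\|Dg_j\|\le2a_j$, where $a_n=1$. Given $g_{j+1}$, lift the images of the radial geodesics through $f$, starting at $x_j$. While a lift stays in $B(x_j,2a_jr_K)$, condition (S2) bounds its speed by $2a_j$. So it cannot leave this ball, whose closure misses $\cs$, and it is defined all the way. This gives $g_j$ and proves (1).

For (2), apply (S2), (S3) and the Lipschitz bound on $\log d$ to the points $g_jy$ and $g_jz$, which are at distance at most $2a_j\dist(y,z)$. The resulting series converge geometrically. Finally, decrease $r_K$ if necessary.
\end{proof}

Put $s=r_0/5$. If $n$ is hyperbolic for $x$ and $u\le5s$, the \emph{pre-ball} $V_n(x,u)$ is the set $g_{x,n}(B(f^nx,u))$. Its diameter is at most $4ue^{-cn}$. The volume distortion of $f^n$ on it is at most $2$, and the heights of its points up to time $n$ differ by less than $1$.

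\begin{Lemma}\label{l.vitali}
Let $u\in\{s/2,s\}$. Any family of pre-balls $V_n(x,u)$ has a countable disjoint subfamily whose enlargements $V_n(x,5u)$ cover the union of the family. Moreover, $\leb V_n(x,5u)\le C\leb V_n(x,u)$.
\end{Lemma}

\begin{proof}
Go through the orders $n$ in increasing order. At each one, select a maximal collection of pre-balls disjoint from each other and from those already selected. Every $V'=V_{n'}(x',u)$ in the family meets a selected $V_n(x,u)$ with $n\le n'$. Since $f^nV'$ has diameter at most $4u$, it lies in $B(f^nx,5u)$. Uniqueness gives $V'\subset V_n(x,5u)$. The last assertion follows from the distortion bound.
\end{proof}

\subsubsection*{Choice of a base point.}
From now on $X\subset G$ is a measurable set with $f(X)\subset X$ and $\leb(X)>0$.

\begin{Lemma}\label{l.ball}
Any such set $X$ contains (mod $0$) a ball of radius $s/2$.
\end{Lemma}

\begin{proof}
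Let $O\supset X$ be open with $\leb(O\setminus X)<\vare$. Cover $X$ by pre-balls $V_n(x,s)\subset O$. By Lemma~\ref{l.vitali}, some disjoint subfamily has total measure at least $\leb(X)/C$. So in one of its members the complement of $X$ has relative measure at most $C\vare/\leb(X)$. Applying $f^n$, we get the same bound, up to a factor $2$, in a ball of radius $s$. Let $\vare\to0$ and take an accumulation point of the centres.
\end{proof}

\begin{Lemma}\label{l.base}
There are a non-periodic point $p\in G$, a ball $B_*$ centred at $p$ and contained (mod $0$) in $X$, an integer $n_0$, and a finite family $\ck$ of branches on $B_*$ with the following property. If $x\in B_*$ and $n\ge n_0$ is hyperbolic for $x$, then $\xi(B_*)\subset B(f^nx,s)$ for some $\xi\in\ck$.
\end{Lemma}

\begin{proof}
Cover $M$ by finitely many open balls $B_i$ of radius $s/4$. Write $i\to j$ if some branch of positive order maps $B_j$ into $B_i$. This relation is transitive. The set $I$ of indices with $B_i\subset X$ (mod 0) is non-empty by Lemma~\ref{l.ball}. If $i\in I$ and $i\to j$, then $j\in I$ by forward invariance. Furthermore,
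\begin{equation}\label{e.arrow}
V_n(x,s)\subset B_i\ \text{ and }\ f^nx\in B_j\quad\Longrightarrow\quad i\to j\qquad(n\ge1).
\end{equation}
Hence every $i\in I$ has a successor. Take an index in $I$ with the fewest successors, and let $i$ be one of those successors. Then $i\to j$ implies $j\to i$. For each such $j$, choose a branch mapping $B_i$ into $B_j$, and let $\ck$ consist of these branches.

Periodic points in $G$ are repelling, so there are only countably many. Choose a non-periodic $p\in B_i\cap G$ and a ball $B_*$ around it with closure in $B_i$. If $n_0$ is large, then $V_n(x,s)\subset B_i$ for all $x\in B_*$ and all hyperbolic times $n\ge n_0$ of $x$. The conclusion follows from \eqref{e.arrow}, because $f^nx\in B_j$ implies $B_j\subset B(f^nx,s)$.
\end{proof}

\section{Construction of the partition}\label{s.partition}

Let
\[
K=1+\max\{\Phi_j(\xi p)-\Phi_{|\xi|}(\xi p):\xi\in\ck,\ 0\le j\le|\xi|\}.
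\]
Let $\cg$ be the family of all branches $g_{z,n}$ such that $n\ge1$, $f^nz=p$ and $n$ is $K$-hyperbolic for $z$. If $g\in\cg$ and $j<|g|$, then $f^j\circ g\in\cg$. By the choice of $K$ and Lemma~\ref{l.branch}(2), for $x,n,\xi$ as in Lemma~\ref{l.base} we have, near $p$,
\begin{equation}\label{e.connect}
g_{x,n}\circ\xi\in\cg .
\end{equation}

Choose $N$ such that $2e^{K-cn}\le e^{-cn/2}$ for $n>N$ and $\sum_{n>N}e^{-cn/2}<1/4$. Since $p$ is not periodic and its orbit avoids $\cs$, there is $r<r_K$ such that the ball $D=B(p,r)$ satisfies
\[
\overline D\subset B_*\setminus\cs,\qquad f^j(\overline D)\cap\overline D=\emptyset\quad(1\le j\le N).
\]
If $g\in\cg$ and $g(D)$ meets $\overline D$, then $|g|>N$, and so $\|Dg\|\le e^{-c|g|/2}\le1/4$. The base of our tower will be $\Delta=B(p,r/2)$.

\subsubsection*{First step: a nested set.}
Following \cite{Pi}, call $(g_1,\dots,g_k)$ a \emph{chain} if the $g_i\in\cg$ have strictly increasing orders, $g_1(D)$ meets $\partial D$, and $g_i(D)$ meets $g_{i+1}(D)$ for $i<k$. Let $Z$ be the union of the sets $g_i(D)$ over all chains, and put $D^*=D\setminus Z$. All orders in a chain exceed $N$, so the diameters of its sets add up to less than $r/2$. Hence $\Delta\subset D^*$.

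\begin{Lemma}\label{l.nested}
If $g\in\cg$ and $g(D^*)$ meets $D^*$, then $g(D)\subset D$ and $g(D^*)\subset D^*$.
\end{Lemma}

\begin{proof}
The branch $g$ belongs to no chain, since $g(D)\not\subset Z$. In particular $g(D)$ misses $\partial D$, so $g(D)\subset D$.

Suppose that $g(D^*)$ meets $g_k(D)$ for some chain $(g_1,\dots,g_k)$. As $g_1(D)\not\subset g(D)$, there is a largest $i$ with $g_i(D)\not\subset g(D)$, and this $g_i(D)$ meets $g(D)$. If $|g_i|<|g|$, then $(g_1,\dots,g_i,g)$ is a chain. If $|g_i|=|g|$, then $g_i=g$. Both are impossible, so $|g_i|>|g|$. The connected set $g_i(D)$ meets $g(\partial D)$. Therefore $(f^{|g|}\circ g_i,\dots,f^{|g|}\circ g_k)$ is a chain. Its last set meets $D^*$, which is a contradiction.
\end{proof}

Suppose that $g(D^*)$ meets $g'(D^*)$, where $g,g'\in\cg$ and $|g|<|g'|$. Applying the lemma to $f^{|g|}\circ g'$ and using uniqueness, we get $g'(D^*)\subset g(D^*)$. For $x\in D^*$ define
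\[
R^*(x)=\inf\{|g|:g\in\cg,\ x\in g(D^*)\},
\]
and let $\ca\subset\cg$ be the set of branches that attain this infimum at some point. The sets $g(D^*)$, $g\in\ca$, form a partition of $\{R^*<\infty\}$, and $R^*=|g|$ on $g(D^*)$.

\subsubsection*{Second step: returning to the ball.}
A \emph{word} $a=g_1\cdots g_k$ of length $k\ge0$ is a string of elements of $\ca$. We identify it with the branch $g_1\circ\dots\circ g_k$ on $D$, whose order is $|a|=\sum|g_i|$. Its \emph{cylinder} is $[a]=a(D^*)$. Distinct words of the same length have disjoint cylinders.

A non-empty word is \emph{decided} if $[a]\subset\Delta$ or $[a]\cap\Delta=\emptyset$. A \emph{block} is a decided word with no decided proper prefix. It is \emph{inner} if $[a]\subset\Delta$, and \emph{outer} otherwise. A \emph{return word} is a word
\[
a=b_0b_1\cdots b_m\qquad(m\ge0)
\]
in which $b_0$ is an inner block and $b_1,\dots,b_m$ are outer blocks. The elements of our partition are the sets $U=a(\Delta)$, with $a$ a return word, and we put $R=|a|$ on $U$.

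\section{The induced map}\label{s.induced}

\subsubsection*{Expansion and distortion.}
Every word $a$ satisfies $\|Da\|\le e^{-c|a|/2}$ and $\|D(f^j\circ a)\|\le2e^Ke^{-c(|a|-j)/2}$ for $0\le j\le|a|$. This gives (M2). Each letter contracts distances by a factor at most $1/4$, so summing Lemma~\ref{l.branch}(2) over the letters gives (M3), in fact for all words. In particular,
\begin{equation}\label{e.dist}
C^{-1}\leb[a]\leb(Y)\le\leb(a(Y))\le C\leb[a]\leb(Y)\qquad(Y\subset D^*).
\end{equation}

\subsubsection*{The Markov property.}
Each $U$ is contained in $\Delta$ and satisfies (M1). Distinct blocks have disjoint cylinders. If a return word $a'$ is obtained from a return word $a$ by adding outer blocks, then $a'(\Delta)\subset a(D^*\setminus\Delta)$. So the sets $U$ are pairwise disjoint.

Lemma~\ref{l.holes} below, whose proof uses only the first step of the construction, shows that $R^*<\infty$ almost everywhere in $D^*$. Hence the cylinders of any given length cover $D^*$ (mod 0). If a word $a$ of length $k\ge1$ is undecided, then $a(D)$ meets $\partial\Delta$ and has diameter at most $2r4^{-k}$. Thus
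\begin{equation}\label{e.undecided}
\sum_{a\text{ undecided of length }k}\leb[a]\le C4^{-k}.
\end{equation}
It follows that the inner blocks cover $\Delta$ and the outer blocks cover $D^*\setminus\Delta$, both mod 0. By \eqref{e.dist} there is $\kappa_0>0$ such that, for every word $a$,
\begin{equation}\label{e.outer}
\sum_{b\text{ outer}}\leb[ab]\le(1-\kappa_0)\leb[a].
\end{equation}
So almost every point of $\Delta$ lies in some $U$. We have obtained a Markov tower with $\Delta\subset X$ (mod 0).

\section{Metric estimates at hyperbolic times}\label{s.metric}

For $t>0$ let $T_t(x)=\inf\{n:\Phi_n(x)\ge t\}$. When finite, this is a hyperbolic time, it is at least $t/A$, and the height at that time is less than $t+A$. Define
\[
X_t=\{x\in D^*:T_t(x)<\infty,\ T_t(x)\le R^*(x)\},\qquad
E_t=\bigcup_{x\in X_t}V_{T_t(x)}(x,s).
\]

\begin{Lemma}\label{l.holes}
There is $\eta_0>0$ such that $\leb(E_t)\le Ce^{-\eta_0t}$ for all $t>0$. In particular, $R^*<\infty$ almost everywhere in $D^*$.
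\end{Lemma}

\begin{proof}
Let $t\ge An_0$ and let $t_0$ be a large constant. If $x\in X_{t+t_0}$, then $x\in X_t$ and $T_{t+t_0}(x)-T_t(x)\ge t_0/A-1$. By Lemma~\ref{l.branch}(1) and uniqueness, $E_{t+t_0}\subset E_t$.

Take $x\in X_t$ and put $n=T_t(x)\ge n_0$. Let $g=g_{x,n}\circ\xi\in\cg$ be as in \eqref{e.connect}, and let $H=g(B(p,r/4))$. Then $H\subset V_n(x,s)$. Since $\ck$ is finite, $\leb(H)\ge C^{-1}\leb V_n(x,s)$. We claim that
\[
H\cap E_{t+t_0}=\emptyset .
\]
Suppose that $y\in H\cap V_{n'}(x',s)$, where $x'\in X_{t+t_0}$ and $n'=T_{t+t_0}(x')$. Up to time $|g|$ the height of $y$ is at most $t+A+1+A\max_{\ck}|\xi|$, whereas $\Phi_{n'}(y)\ge t+t_0-1$. If $t_0$ is large, then $n'-|g|$ is positive, and so large that $f^{|g|}V_{n'}(x',s)$ has diameter less than $r/4$. This set contains $f^{|g|}y\in B(p,r/4)$, so it lies in $\Delta$. Uniqueness gives $x'\in g(\Delta)\subset g(D^*)$. Thus $R^*(x')\le|g|<n'$, contrary to $x'\in X_{t+t_0}$. The claim follows.

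Apply Lemma~\ref{l.vitali} to the pre-balls that make up $E_t$. The sets $H$ inside the selected pre-balls are disjoint, so $\leb(E_t\setminus E_{t+t_0})\ge C^{-1}\leb(E_t)$. This gives the exponential bound. Finally, $D^*\subset G$ (mod 0), and a point of $G\cap D^*$ with $R^*=\infty$ belongs to every $E_t$.
\end{proof}

For $g\in\ca$ put $w(g)=\max\{0,\sup_{y\in D}\Phi_{|g|}(gy)\}$, and extend $w$ additively to words. Then $\Phi_{|a|}\le w(a)$ on $[a]$. Let $\mathcal W$ be the set of all prefixes of return words, including the empty word and the return words themselves.

\begin{Lemma}\label{l.weights}
If $\eta_1\in(0,\eta_0)$ is small enough, then $\sum_{a\in\mathcal W}e^{\eta_1w(a)}\leb[a]<\infty$.
\end{Lemma}

\begin{proof}
If $g\in\ca$ and $w(g)>t+1$, then $[g]\subset X_t$ by Lemma~\ref{l.branch}(2). So Lemma~\ref{l.holes} shows that $\sum_{g\in\ca}(e^{\eta w(g)}-1)\leb[g]\to0$ as $\eta\to0$. By \eqref{e.dist} there is $\vare(\eta)\to0$ such that
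\[
\sum_{g\in\ca}e^{\eta w(g)}\leb[ag]\le(1+\vare(\eta))\leb[a]\quad\text{for every word }a .
\]
Hence the sum of $e^{\eta w(a)}\leb[a]$ over all words of length $k$ is at most $(1+\vare(\eta))^k$.

Let $\mathcal U$ be the set of words with no decided proper prefix. By \eqref{e.undecided} and the Cauchy--Schwarz inequality, for small $\eta$,
\begin{equation}\label{e.U}
\sum_{a\in\mathcal U}e^{\eta w(a)}\leb[a]\le C\sum_{k\ge0}2^{-k}(1+\vare(2\eta))^{k/2}<\infty .
\end{equation}
All blocks belong to $\mathcal U$, so the sum of $(e^{\eta w(b)}-1)\leb[b]$ over blocks tends to $0$ with $\eta$. By \eqref{e.dist} and \eqref{e.outer}, for small $\eta$,
\[
\sum_{b\text{ outer}}e^{\eta w(b)}\leb[ab]\le(1-\kappa_0/2)\leb[a]\quad\text{for every word }a .
\]
Thus the sum of $e^{\eta w(a)}\leb[a]$ over return words converges. Every element of $\mathcal W$ either belongs to $\mathcal U$ or is a return word followed by an element of $\mathcal U$. We conclude by \eqref{e.dist} and \eqref{e.U}.
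\end{proof}

Let $H_{n,t}$ be the set of points for which $n$ is a hyperbolic time and $\Phi_n\ge t$.

\begin{Proposition}\label{p.key}
For all $n\ge0$, $t\in\mathbb R$ and measurable $Y\subset M$,
\[
\leb\{x\in\Delta\cap H_{n,t}:R(x)>n,\ f^nx\in Y\}\le Ce^{-\eta_1t}\leb(Y).
\]
\end{Proposition}

\begin{proof}
We first prove the same bound for $D^*$ and $R^*$. Let $Q=\{x\in D^*\cap H_{n,t}:R^*(x)>n\}$. If $t>0$ and $x\in Q$, then $x\in X_t$. Since $f^{T_t(x)}\circ g_{x,n}$ is $2$-Lipschitz,
\[
V_n(x,s/2)\subset V_{T_t(x)}(x,s)\subset E_t .
\]
For $t\le0$ put $E_t=M$. Apply Lemma~\ref{l.vitali} to the pre-balls $V_n(x,s/2)$ with $x\in Q$, and let $x_i$ be the selected points. Bounded distortion gives
\begin{align*}
\leb(Q\cap f^{-n}Y)&\le\sum_i\leb\big(V_n(x_i,5s/2)\cap f^{-n}Y\big)\\
&\le C\leb(Y)\sum_i\leb V_n(x_i,s/2)\le Ce^{-\eta_1t}\leb(Y).
\end{align*}

Now let $x$ belong to the set in the statement, and let $a\in\mathcal W$ be the longest prefix of its return word with $|a|\le n$. Then $x=a(y)$, where
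\[
y\in D^*\cap H_{n-|a|,\,t-w(a)},\qquad R^*(y)>n-|a|,\qquad f^{n-|a|}y\in Y.
\]
By the first part and \eqref{e.dist}, the points $x$ with a given $a$ have measure at most $C\leb[a]\,e^{-\eta_1(t-w(a))}\leb(Y)$. Sum over $a$, using Lemma~\ref{l.weights}.
\end{proof}

\section{Asymptotic estimates for the return time}\label{s.tail}

Let $\lambda_1>c$. Let $\tau_n(x)$ be the last time $t\in[0,n]$ at which $\psi_t(x)-\lambda_1t$ attains its maximum over $[0,n]$. If $\tau_n(x)=t$, then $x\in H_{t,(\lambda_1-c)t}$, and $\psi_j(f^tx)<\lambda_1j$ for $1\le j\le n-t$. Proposition~\ref{p.key}, applied at time $t$, gives
\begin{equation}\label{e.last}
\leb\{R>n,\ \tau_n=t\}\le Ce^{-\eta_2t}\leb\{y:\psi_j(y)<\lambda_1j\text{ for }1\le j\le n-t\},
\end{equation}
where $\eta_2=\eta_1(\lambda_1-c)$. The next proposition is where the extra power of $n$ is gained. Put $I_n=\int_\Delta\min\{R,n\}\,d\leb$.

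\begin{Proposition}\label{p.renewal}
If $\lambda'>c$, there are $C,\eta>0$ such that, for all $n\ge1$,
\[
\leb\{R>n\}\le C\Big(I_n\,\frac{\leb(\Delta\cap\Lambda_n)}n+e^{-\eta n}\Big).
\]
\end{Proposition}

\begin{proof}
Choose $\lambda_1>c$ and $\theta\in(0,1)$ with $\lambda_1+2A\theta<\lambda'$. Let
\[
Y_n=\{y\in\Delta:R(y)>n,\ \tau_n(y)\le\theta n\}.
\]
By \eqref{e.last}, $\leb\{R>n\}\le\leb(Y_n)+Ce^{-\eta_2\theta n}$. For $y\in Y_n$, the definition of $\tau_n$ gives
\begin{equation}\label{e.low}
\psi_j(y)\le\lambda_1j+A\theta n\qquad(0\le j\le n).
\end{equation}

Let $R_k=\sum_{i<k}R\circ F^i$, and consider the sets
\[
W_k=\{x\in\Delta:R_k(x)\le\theta n,\ F^kx\in Y_n\},\qquad k\ge0 .
\]
They are pairwise disjoint, because $R_k<n<R_{k+1}$ on $W_k$. If $x\in W_k$, then by \eqref{e.low}
\[
\psi_n(x)=\psi_{R_k(x)}(x)+\psi_{n-R_k(x)}(F^kx)\le A\theta n+\lambda_1n+A\theta n<\lambda'n .
\]
So $W_k\subset\Delta\cap\Lambda_n$. The function $R_k$ is constant on each full branch domain of $F^k$. Bounded distortion therefore yields
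\begin{equation}\label{e.count}
\leb(Y_n)\sum_{k\ge0}\leb\{R_k\le\theta n\}\le C\sum_{k\ge0}\leb(W_k)\le C\leb(\Delta\cap\Lambda_n).
\end{equation}
By Markov's inequality and bounded distortion again,
\[
\leb\{R_k>\theta n\}\le\frac1{\theta n}\sum_{i<k}\int_\Delta\min\{R\circ F^i,n\}\,d\leb\le\frac{CkI_n}n .
\]
Thus $\leb\{R_k\le\theta n\}\ge\leb(\Delta)/2$ for at least $n/(CI_n)$ values of $k\ge0$. Inserting this in \eqref{e.count} completes the proof.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Take $c=\lambda'/2$. The hypothesis implies $\liminf\leb(\Lambda_n)=0$. So almost every point lies outside infinitely many $\Lambda_n$, and $\leb(G)=1$.

Consider the tower constructed from any admissible set $X$. Since $I_{n+1}=I_n+\leb\{R>n\}$ and $I_n\ge\leb(\Delta)$, Proposition~\ref{p.renewal} gives
\[
I_{n+1}\le I_n\Big(1+C\,\frac{\leb(\Lambda_n)}n+Ce^{-\eta n}\Big).
\]
Hence $I_n$ is bounded, and the same proposition gives the stated estimate.

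Start with $X=G$. Having found bases $\Delta^1,\dots,\Delta^i$, let $X$ be the set of points of $G$ that never enter them. If $\leb(X)>0$, construct a new tower with base $\Delta^{i+1}\subset X$ (mod 0). The set of points of $G$ that visit $\Delta^i$ infinitely often is forward invariant and has positive measure. By Lemma~\ref{l.ball} it contains (mod 0) a ball of radius $s/2$. These sets are disjoint (mod 0) for different $i$, so the process stops.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.first}]
Take $c=\lambda'/2$. Preimages of null sets are null, so we may iterate $h$ and find that almost every point satisfies $\psi_n\ge\lambda'n$ infinitely often. Thus $\leb(G)=1$, and we choose the towers as above. Summing \eqref{e.last} over $t$, with $\lambda_1=\lambda'$, gives the inequality. For the last assertion, split the sum at $t=n/2$ and note that a sequence of polynomial type is bounded below by a power of $n$.
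\end{proof}

We use Young's theorem \cite[Theorems 1, 3 and 4]{Yo} in the following form. \emph{If a Markov tower has $\gcd R=1$ and $\leb\{R>n\}=O(n^{-\gamma-1})$, then the measure it generates has correlations decaying at rate $n^{-\gamma}$, and it satisfies the Central Limit Theorem for H\"older observables if $\gamma>1$.} Property (M2) ensures that H\"older functions on $M$ lift to the class of observables used in \cite{Yo}.

\begin{proof}[Proof of Theorem~\ref{t.stat}]
For each tower in the Main Theorem put $q=\gcd R$. Apply Young's theorem to $f^q$ with return time $R/q$, and let $\mu_0$ be the resulting measure. Almost every point of the base lies in the basin of $\frac1q\sum_{j<q}f^j_*\mu_0$, so the basins cover almost all of $M$.

Suppose that there is a dense orbit avoiding $\cs$ and that there is a second tower. The orbit passes from $\Delta^2$ to $\Delta^1$, and so does an open subset of $\Delta^2$. This contradicts the choice of $\Delta^2$.
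\end{proof}

\section{From correlations to return times}\label{s.converse}

We first replace Lebesgue measure by an invariant measure in the Main Theorem. The argument for the integrability of $R$ is in the spirit of \cite{Pi,ADL}.

\begin{Proposition}\label{p.mu}
Let $\mu$ be an ergodic acip with $\psi\in L^1(\mu)$ and $\int\psi\,d\mu>\lambda'>0$. Then $\mu$ is generated by a Markov tower with
\[
\leb\{R>n\}\le C\big(\mu(\Lambda_n)/n+e^{-\eta n}\big).
\]
\end{Proposition}

\begin{proof}
Take $c=\lambda'/2$. Let $X$ be the set of points whose whole orbit lies in the set where $d\mu/d\leb>0$ and $\psi_n/n\to\int\psi\,d\mu$. Then $\mu(X)=1$ and $f(X)\subset X\subset G$. Construct the tower from $X$.

By Lemma~\ref{l.weights}, the positive part of $x\mapsto\Phi_{R(x)}(x)$ is integrable on $\Delta$. Birkhoff's theorem for $F$ then gives $\limsup\Phi_{R_k}/k<\infty$ almost everywhere. But $\Phi_{R_k}/R_k\to\int\psi\,d\mu-c>0$. Hence $\limsup R_k/k<\infty$, and $R$ is integrable.

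The measure generated by the tower is an acip carried by $X$. It is therefore absolutely continuous with respect to $\mu$, and equal to $\mu$ by ergodicity. In particular $\leb\le C\mu$ on $\Delta$. Now apply Proposition~\ref{p.renewal}.
\end{proof}

We need the large deviation estimate of Melbourne and Nicol \cite{MN,Me}, in the form given in \cite[Theorem 3.1]{BS}. \emph{If $\varphi$ is bounded and $\mathcal C_n(\varphi,\chi)\le C_\varphi\|\chi\|_\infty n^{-\gamma}$ for all bounded $\chi$ and all $n\ge1$, then}
\begin{equation}\label{e.LD}
\mu\Big\{\sup_{k\ge n}\Big|\frac{\varphi_k}k-\int\varphi\,d\mu\Big|>\vare\Big\}\le C_{\vare,\gamma}\,(1+C_\varphi+\|\varphi\|_\infty)^{b_\gamma}\,n^{-\gamma},
\end{equation}
\emph{where $b_\gamma$ depends only on $\gamma$.}

\begin{proof}[Proof of Theorem~\ref{t.equiv}]
Assume (a) and apply Young's theorem to $f^q$, with $q=\gcd R$. The measure $\mu_0$ so obtained is absolutely continuous with respect to $\mu$. Since $\mu$ is mixing, $\mu_0=\mu$. Replacing $\chi$ by $\chi\circ f^j$ for $j<q$ gives (b). Next, (b) implies (c) by \eqref{e.LD} and uniform approximation by Lipschitz functions.

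Assume (c). As all exponents are positive, the subadditive ergodic theorem gives $m\ge1$ with $\int\log\|(Df^m)^{-1}\|\,d\mu<0$. We check that (c) also holds for $f^m$. Let $e_n(x)$ be the empirical measure of $x$ under $f^m$ at time $n$. Then $\bar e_n(x)=\frac1m\sum_{j<m}f^j_*e_n(x)$ is its empirical measure under $f$ at time $mn$. If $n_i\to\infty$ and $\bar e_{n_i}(x_i)\to\mu$, then any limit of $e_{n_i}(x_i)$ is $f^m$-invariant and bounded by $m\mu$, so it equals $\mu$. Consequently, for each weak neighbourhood $\mathcal O$ of $\mu$ there is a neighbourhood $\mathcal O'$ such that $\bar e_n\in\mathcal O'$ implies $e_n\in\mathcal O$ for large $n$. We may take $\mathcal O'$ to be defined by finitely many continuous functions, so (c) holds for $f^m$.

Apply Proposition~\ref{p.mu} to $f^m$, for which $\psi$ is continuous. Multiplying the return time by $m$ gives a tower for $f$ as in (a).
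\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.sing}(1)]
We truncate $\psi$, as in \cite{AFLV}, but at a logarithmic distance from $\cs$. By (S1), $|\psi|\le C(1+|\log d|)$, which is integrable by \eqref{e.near}. For small $\delta$ we can write $\int\psi\,d\mu=\lambda'+3\vare$ with $\lambda',\vare>0$.

Fix a large $n$. Put $u=(\log n)^{-2/\kappa}$ and $v=n^{-(\gamma+1)/\kappa}$, and choose $H=C\log n$ so that $|\psi|\le H$ on $\{d\ge v\}$. Let $\zeta:M\to[0,1]$ be $u^{-1}$-Lipschitz, equal to $0$ on $\{d\le u\}$ and to $1$ on $\{d\ge2u\}$. Define
\[
\phi=\zeta\psi-(1-\zeta)H .
\]
Then $\phi\le\psi$ on $\{d\ge v\}$. Also $\int|\phi-\psi|\,d\mu\le\int_{\{d<2u\}}(|\psi|+H)\,d\mu$, which tends to $0$ as $n\to\infty$. By (S2), the $\alpha$-H\"older norm of $\phi$ is bounded by a power of $\log n$. So if $Q$ is a suitable power of $\log n$, the $Q$-Lipschitz function $\varphi(x)=\inf_y(\phi(y)+Q\dist(x,y))$ satisfies $\phi-\vare\le\varphi\le\phi$. In particular $\int\varphi\,d\mu\ge\lambda'+\vare$.

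A point of $\Lambda_n$ either enters $\{d<v\}$ before time $n$ or satisfies $\varphi_n<\lambda'n$. By \eqref{e.near} and \eqref{e.LD},
\[
\mu(\Lambda_n)\le Cnv^\kappa+C(\log n)^bn^{-\gamma}
\]
for some $b$. Since $nv^\kappa=n^{-\gamma}$, Proposition~\ref{p.mu} finishes the proof.
\end{proof}

\section{Examples}\label{s.examples}

Both lower bounds rest on the following remark. Suppose that a tower generates $\mu$. Then $\mu$ is the image, under $(x,i)\mapsto f^ix$, of an invariant probability on $\{(x,i):0\le i<R(x)\}$. Call the visits to the level $i=0$ \emph{returns}. If no point above a set $W\subset M$ has a return during the time interval $[j,n]$, then by invariance
\begin{equation}\label{e.noreturn}
\mu(W)\le C\sum_{k\ge n-j}\leb\{R>k\}.
\end{equation}

\subsection{Optimality of the Main Theorem}

Let $\alpha=1/(1+\gamma)$. Let $f$ be a circle map of degree two, of class $C^2$ away from $0$, with $f(x)=x+x|x|^\alpha$ near $0$ and $f'>1$ away from $0$. We take $\cs=\emptyset$. By \cite[Section 6]{Yo}, $f$ has a unique acip $\mu$, and its correlations decay at rate $n^{-\gamma}$. The density of $\mu$ is bounded below on the base of a tower, hence everywhere, since an iterate of that base covers the circle. With $\lambda=\int\log f'\,d\mu$, estimate \eqref{e.LD} gives $\leb(\Gamma_n)=O(n^{-\gamma})$.

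Consider any Markov tower with integrable return time. Let $\sigma$ be as in (M2), and let $I$ be a small interval around $0$ on which $f'<\sigma^{-1/2}$. By (M2), the derivative along the last $j$ steps before a return is at least $C^{-1}\sigma^{-j}$. So, for a large fixed $j$, no point above $W_n=\bigcap_{i=0}^nf^{-i}I$ has a return during $[j,n]$. On the other hand,
\[
\mu(W_k)-\mu(W_{k+1})=\mu(f^{-1}W_k\setminus I)\ge C^{-1}\leb(W_k)\ge C^{-1}k^{-1/\alpha}.
\]
Thus $\mu(W_n)\ge C^{-1}n^{-\gamma}$, and \eqref{e.noreturn} rules out $\leb\{R>n\}=o(n^{-\gamma-1})$.

\subsection{Proof of Theorem~\ref{t.sing}(2)}

We add to the doubling map an infinite sequence of traps. An orbit in a trap follows the previous dynamics except at one step in $r+1$, so H\"older observables hardly detect the trap. Yet a trapped orbit never reaches large scale. The notation here is independent of the earlier sections.

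Let $\mathcal M$ be the class of maps $g$ of $[0,1)$ with a finite partition $\cz$ into intervals such that:
\begin{itemize}
\item each atom is mapped increasingly and affinely onto a union of atoms;
\item the transition matrix is primitive;
\item the first atom is $[0,2^{-l})$ for some $l\ge1$, and $g(x)=2x$ there.
\end{itemize}
Such a map has an acip $m$ whose density $\varrho$ is positive and constant on atoms. Let $\cl$ be its transfer operator with respect to $\leb$. By the theory of finite Markov chains, there are $C$ and $\theta<1$ such that $n$-cylinders have length at most $C\theta^n$, and
\begin{equation}\label{e.chain}
\Big\|\cl^n(\varphi\varrho)-\varrho\int\varphi\,dm\Big\|_\infty\le C\theta^n\|\varphi\|_a .
\end{equation}
Here $\theta$ depends on the H\"older exponent $a$. The same bound holds for functions $\varphi$ constant on atoms, with the $L^1$ norm on the right. Put
\[
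K_a(g)=\sup_{n\ge1}\ \sup_{\|\varphi\|_a\le1}n^\gamma\Big\|\cl^n(\varphi\varrho)-\varrho\int\varphi\,dm\Big\|_1<\infty .
\]

\subsubsection*{Adding one trap.}
Fix $g\in\mathcal M$ and let $L$ be a large integer. Constants may depend on $g$, $a$ and $\gamma$, but not on $L$. Put $J=[2^{-L-1},2^{-L})$ and $r=\lfloor L/\log L\rfloor$, and define $p$, $t$, $N$ by
\[
p^{1+\gamma}=|J|\,r^\gamma(\log L)^{1+\gamma},\qquad t=m(J)\frac{1-p}p,\qquad N=\lceil r/p\rceil .
\]
Then $p$, $t$, $N|J|$ and $|J|/t$ are exponentially small in $L$. Moreover $\log N\asymp L$ and $tN^\gamma\asymp(\log L)^{-1-\gamma}$.

Points of $J$ need more than $L-l$ steps to come back to $J$, so the sets $g^{-j}J$, $0\le j\le r$, are disjoint. Let $\Sigma$ be their union. The set $g^{-j}J$ consists of at most $(\#\cz)^j$ \emph{pieces}, one in each $j$-cylinder that it meets, and $g^j$ maps each piece affinely onto $J$.

Define $\tilde g=g$ outside $J$. Divide $J$ into an \emph{escape interval} of length $p|J|$ and, for each piece $I$ of $g^{-r}J$, a \emph{trapping interval} of length $(1-p)|J|\,m(I)/m(J)$. Let $\tilde g$ map the escape interval onto $g(J)$ and each trapping interval onto its piece $I$, increasingly and affinely.

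Let $\cz'$ be the refinement of $\cz$ by the points $2^{-j}$, $l\le j\le L+r+1$, and by the endpoints of the pieces of $g^{-j}J$, $j\le r$. It is a Markov partition for $g$, and $J$ is one of its atoms. Let $\cv$ be the space of functions constant on the atoms of $\cz'$. The new endpoints reach endpoints of $\cz$ within $2L$ steps, so
\begin{equation}\label{e.step}
\cl^{2L}u\text{ is constant on the atoms of }\cz\quad\text{for all }u\in\cv .
\end{equation}
Subdividing $J$ gives a Markov partition for $\tilde g$, with first atom $[0,2^{-L-r-1})$. The iterates of any atom meet $J$, and eventually contain an atom of $\cz$ by way of the escape interval. Also $\tilde g(E)\supset g(E)$ for each union $E$ of atoms of $\cz$. So $\tilde g\in\mathcal M$. We use tildes for the objects associated with $\tilde g$.

Let $b_j=\varrho\,1_{g^{-j}J}/m(J)$. Then $\tilde\cl b_j=b_{j-1}$ for $1\le j\le r$, and
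\[
\tilde\cl b_0=p\cl b_0+(1-p)b_r,\qquad\tilde\cl\varrho=\varrho+(1-p)m(J)(b_r-\cl b_0).
\]
It follows that
\begin{equation}\label{e.density}
\tilde\varrho=\frac{\varrho+t(b_0+\dots+b_r)}{1+(r+1)t}.
\end{equation}
Let $W$ be the set of points whose $\tilde g$-orbit stays in $\Sigma$ up to time $N$. Such an orbit visits $J$ once every $r+1$ steps. Therefore $\tilde m(W)\ge C^{-1}rt(1-p)^{N/r+1}$, and
\begin{equation}\label{e.trapped}
N^\gamma\tilde m(W)\ge C^{-1}L(\log L)^{-2-\gamma}.
\end{equation}

\begin{Lemma}\label{l.trap}
For each $a\in(0,1]$ we have $\limsup_{L\to\infty}K_a(\tilde g)\le K_a(g)$.
\end{Lemma}

\begin{proof}
Let $\|\varphi\|_a\le1$, and put $\bar\varphi=\varphi-\int\varphi\,dm$ and $\tilde\varphi=\varphi-\int\varphi\,d\tilde m$. We must estimate the non-increasing sequence $c_n=\|\tilde\cl^n(\tilde\varphi\tilde\varrho)\|_1$.

\emph{Short times.} The two maps agree outside $J$, so
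\begin{equation}\label{e.agree}
\|\tilde\cl^n(\bar\varphi\varrho)-\cl^n(\bar\varphi\varrho)\|_1\le Cn|J| .
\end{equation}
Together with \eqref{e.density}, this gives $n^\gamma c_n\le K_a(g)+o(1)$ uniformly for $n\le L^3$.

\emph{Intermediate times.} For $n\ge j$, estimate \eqref{e.chain} gives
\[
\|\tilde\cl^n(\bar\varphi b_j)\|_1\le\|\cl^j(\bar\varphi b_j)\|_1=\frac1{m(J)}\int_J|\cl^j(\bar\varphi\varrho)|\,d\leb\le C\theta^j .
\]
Summing over $j$ and using \eqref{e.chain}, \eqref{e.density} and \eqref{e.agree} with $n=L^2$, we get $\|\tilde\cl^{L^2}(\bar\varphi\tilde\varrho)\|_1\le Ct$. This also bounds $|\int\bar\varphi\,d\tilde m|$. Hence
\begin{equation}\label{e.middle}
c_n\le Ct\qquad(n\ge L^2).
\end{equation}

\emph{Long times.} Put $T=\lceil N\log L\rceil$. We claim that $\|\tilde\cl^Tu-\varrho\|_1=o(1)$, uniformly over probability densities $u\in\cv$. Split $u$ according to whether the orbit meets $J$ in the first $2L$ steps.

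Let the part that does not meet $J$ evolve under $g$. By \eqref{e.step} it is bounded by $C$ from time $2L$ on, and it is constant on the atoms of $\cz$ at time $4L$. So the mass that meets $J$ before time $T$ is at most $CT|J|=o(1)$. By \eqref{e.chain}, at time $T$ this part is within $o(1)$ of a multiple of $\varrho$.

The other part is uniformly distributed on $J$ at each visit until it escapes. All of it but a proportion $(1-p)^{T/(4r)}=o(1)$ escapes before time $T/2$. It is then uniform on $g(J)$, and $L-l$ steps later it is uniform on $[2^{-l},2^{-l+1})$, which is a union of atoms of $\cz$. The preceding argument applies from that moment on. This proves the claim. For large $L$ it follows that
\begin{equation}\label{e.contract}
\|\tilde\cl^Tu\|_1\le\tfrac12\|u\|_1\quad\text{for all }u\in\cv\text{ with }\textstyle\int u\,d\leb=0 .
\end{equation}

Next we bound the lengths of the cylinders of $\tilde g$. In the Markov chain associated with $\tilde g$, a transition into a given subinterval of $J$ has probability at most $\max\{p,C\theta^r\}\le1/2$. A given string of $3L$ transitions outside $J$ has probability at most $C\theta^L\le1/2$, by \eqref{e.step}. So $n$-cylinders have length at most $C2^{-n/(4L)}$.

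Let $n>L^3$ and $n'=\lfloor n/2\rfloor$. Replace $\tilde\varphi$ by its $\tilde m$-averages on $n'$-cylinders, with a uniform error of at most $C2^{-an/(8L)}$. After multiplication by $\tilde\varrho$, the new function is sent by $\tilde\cl^{n'}$ to an element of $\cv$ with integral zero. By \eqref{e.middle} and \eqref{e.contract},
\[
c_n\le Ct\,2^{-n/(2T)}+C2^{-an/(8L)} .
\]
Thus $\sup_{n>L^3}n^\gamma c_n\le CtT^\gamma+o(1)$. This tends to $0$, because $tT^\gamma\asymp1/\log L$.
\end{proof}

\subsubsection*{Passing to the limit.}
Let $g_0$ be the doubling map, and obtain $g_k$ from $g_{k-1}$ by adding a trap with parameter $L_k$. We give the index $k$ to the corresponding objects. Put $q=1+\gamma/2$. By \eqref{e.density},
\[
\|\tilde\varrho-\varrho\|_q\le C\big(rt+(r|J|)^{1/q}/p\big)\to0\quad\text{as }L\to\infty .
\]
The slope of $\tilde g$ is $2/p$ on the escape interval, and it lies in $[C^{-1},C]$ on the trapping intervals. Using also Lemma~\ref{l.trap} and \eqref{e.trapped}, we can choose the $L_k$ successively so that:
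\begin{enumerate}
\item[(i)] $K_a(g_k)\le K_a(g_{k-1})+2^{-k}$ for $a=1,\frac12,\dots,\frac1k$;
\item[(ii)] $\|\varrho_k-\varrho_{k-1}\|_q\le2^{-k}$, $\varrho_k\ge(1-2^{-k-1})\varrho_{k-1}$ and $\leb(\Sigma_k)\le2^{-k}$;
\item[(iii)] $J_k$ has at most $|J_k|^{-1/2}$ subintervals, with slopes in $[|J_k|,|J_k|^{-1}]$;
\item[(iv)] $N_k^\gamma m_k(W_k)\ge(\log N_k)^{1-1/k}$;
\item[(v)] the set $W_k'$ of points of $W_k$ whose $g_k$-orbit avoids $[0,2^{-L_{k+1}})$ up to time $N_k$ satisfies $m_k(W_k')\ge m_k(W_k)/2$.
\end{enumerate}

Let $f$ be the circle map equal to $g_k$ on each $J_k$ and to the doubling map elsewhere. Let $\cs$ consist of $0$ and the endpoints of the subintervals of all the $J_k$. Conditions (S2) and (S3) are trivial. Condition (iii) gives (S1) with $\beta=1$, and also $\leb\{d<\vare\}\le C\vare^{1/2}$.

By (ii), the densities $\varrho_k$ converge in $L^q$ to the density of a probability $\mu$. This density has $L^q$ norm at most $2$, and $\mu\ge m_k/2$ for every $k$. H\"older's inequality gives \eqref{e.near} and $\mu(J_k)\le2|J_k|^{1-1/q}$. By (iii), $\int\log f'\,d\mu>0$ provided $L_1$ is large. For fixed $n$ we have $f^n=g_k^n$ outside a set whose measure tends to $0$ as $k\to\infty$. So $\mu$ is invariant, and by (i) its correlations decay at rate $n^{-\gamma}$. Thus all the hypotheses of Theorem~\ref{t.sing}(1) hold. Being ergodic and equivalent to $\leb$, the measure $\mu$ is the only acip.

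Finally, consider any Markov tower for $f$ with integrable return time, and take $k$ with $2^{-k}<\leb(\Delta)$. We claim that no point above $W_k'$ has a return during $[r_k+1,N_k]$. Suppose that a point above $x\in W_k'$ does. The orbit of $x$ visits $J_k$ at some time $j\le r_k$. Let $n\le N_k$ be the first return after time $j$. By (M1) there is an interval $Y\ni f^jx$ with $f^{n-j}Y=\Delta$ such that $f^iY$ avoids $\cs$ for $i<n-j$. Each of these intervals lies in the same component of the complement of $\cs$ as $f^{j+i}x$. Hence $f=g_k$ on it, and it lies in a trapping interval whenever $f^{j+i}x\in J_k$. By induction, $f^iY\subset\Sigma_k$ for all $i\le n-j$. So $\Delta\subset\Sigma_k$, contradicting (ii).

By \eqref{e.noreturn}, (iv) and (v), for all large $k$,
\[
\sum_{i\ge N_k/2}\leb\{R>i\}\ge C^{-1}N_k^{-\gamma}(\log N_k)^{1-1/k}.
\]
This is incompatible with $\leb\{R>n\}=O(n^{-\gamma-1}(\log n)^b)$ for any $b<1$. \qed

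\begin{thebibliography}{AFLV}

\bibitem[Al]{Al} J. F. Alves, \emph{SRB measures for non-hyperbolic systems with multidimensional expansion}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000), 1--32.

\bibitem[ABV]{ABV} J. F. Alves, C. Bonatti, M. Viana, \emph{SRB measures for partially hyperbolic systems whose central direction is mostly expanding}, Invent. Math. 140 (2000), 351--398.

\bibitem[ADL]{ADL} J. F. Alves, C. L. Dias, S. Luzzatto, \emph{Geometry of expanding absolutely continuous invariant measures and the liftability problem}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013), 101--120.

\bibitem[AFLV]{AFLV} J. F. Alves, J. M. Freitas, S. Luzzatto, S. Vaienti, \emph{From rates of mixing to recurrence times via large deviations}, Adv. Math. 228 (2011), 1203--1236.

\bibitem[ALP]{ALP} J. F. Alves, S. Luzzatto, V. Pinheiro, \emph{Markov structures and decay of correlations for non-uniformly expanding dynamical systems}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 22 (2005), 817--839; arXiv:math/0205191.

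\bibitem[AMM]{AMM} J. F. Alves, J. S. Matias, I. Melbourne, \emph{Martingale methods for maximal large deviations and Young towers}, arXiv:2605.05968 (2026).

\bibitem[BM]{BM} C. Bose, R. Murray, \emph{First hyperbolic times for intermittent maps with unbounded derivative}, arXiv:1307.7407.

\bibitem[BS]{BS} L. A. Bunimovich, Y. Su, \emph{Maximal large deviations and slow recurrences in weakly chaotic systems}, arXiv:2208.03603.

\bibitem[Go]{Go} S. Gou\"ezel, \emph{Decay of correlations for nonuniformly expanding systems}, Bull. Soc. Math. France 134 (2006), 1--31.

\bibitem[Me]{Me} I. Melbourne, \emph{Large and moderate deviations for slowly mixing dynamical systems}, Proc. Amer. Math. Soc. 137 (2009), 1735--1741.

\bibitem[MN]{MN} I. Melbourne, M. Nicol, \emph{Large deviations for nonuniformly hyperbolic systems}, Trans. Amer. Math. Soc. 360 (2008), 6661--6676.

\bibitem[Pi]{Pi} V. Pinheiro, \emph{Expanding measures}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011), 889--939.

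\bibitem[Sp]{Sp} F. Spitzer, \emph{A combinatorial lemma and its application to probability theory}, Trans. Amer. Math. Soc. 82 (1956), 323--339.

\bibitem[Yo]{Yo} L.-S. Young, \emph{Recurrence times and rates of mixing}, Israel J. Math. 110 (1999), 153--188.

\end{thebibliography}

\end{document}
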